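\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\vN}{\mathcal N}
\newcommand{\BS}{\mathrm{BS}}

\begin{document}

\title{Torsion-free groups without a Lehmer gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lehmer's problem for a group $G$ asks whether the Fuglede--Kadison determinants of elements of $\Z G$ have a gap above $1$. We show that the gap can fail for torsion-free groups. It fails for the one-relator group $\BS(2,3)$, for Thompson's group $F$, and for $H\wr\Z$ whenever $H$ is torsion-free and nonabelian. In each case explicit four-term elements have determinants tending to $1$ from above. In a certain finitely generated torsion-free solvable group, three terms suffice, and every positive real number is the entropy of an ergodic algebraic action of that group. This answers a question of Chung and Thom in the negative.
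\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group, $\vN(G)$ its von Neumann algebra, and $\tau$ the canonical trace. For $f\in\vN(G)$ put
\[
 m(f)=\tau(\log|f|)\in[-\infty,\infty),\qquad \log0=-\infty .
\]
If $m(f)>-\infty$, then $f$ is injective on $\ell^2(G)$ and $\exp m(f)$ is its Fuglede--Kadison determinant. For $G=\Z^d$, $m(f)$ is the logarithmic Mahler measure. L\"uck \cite[\S3]{Lueck} defines the \emph{Lehmer constant}
\[
 \Lambda_1^w(G)=\inf\{\exp m(f): f\in\Z G,\ m(f)>0\}.
\]
He also defines variants $\Lambda^w(G)$, $\Lambda_1(G)$ and $\Lambda(G)$, which allow matrices or non-injective operators and lie between $1$ and $\Lambda^w_1(G)$. He asks for which groups these constants exceed $1$. For $\Lambda_1^w(\Z)$ this is Lehmer's problem. If $G$ has finite subgroups of unbounded order, then all four constants equal $1$, so the main case is that of torsion-free groups.

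For amenable groups the problem was posed earlier, in dynamical form. For a countable left $\Z G$-module $M$, let $\rho(M)$ be the entropy of the action of $G$ on the Pontryagin dual of $M$.

\medskip
\noindent\textbf{Question} (Chung and Thom \cite[Question~4.7]{CT}).
\emph{Let $G$ be a torsion-free amenable group. Is there a constant $c>0$ such that $\rho(M)>c$ for every $M$ with $\rho(M)\ne0$?}

\subsection*{Previous results}
Lehmer's polynomial gives $\Lambda_1^w(G)\le1.17628\ldots$ for every nontrivial torsion-free group. L\"uck \cite[Example~13.2]{Lueck} observed that $L^2$-torsion does better for the fundamental group of the Weeks manifold $W$. It gives
\[
 \Lambda^w(\pi_1W)\le\exp(\operatorname{vol}(W)/6\pi)=1.0512\ldots .
\]
Ben Aribi \cite{BA} treated further hyperbolic $3$-manifolds, and proved $\Lambda^w_1(G)\le2/\sqrt3=1.1547\ldots$ when $G$ contains a nonabelian free group. He records that for torsion-free amenable groups, Lehmer's number remained the best known bound.

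In the other direction, there is a gap for polynomials with a bounded number of terms \cite{Dob}. L\"uck \cite[\S3]{Lueck} notes that this extends to $\Z^d$, and asks whether it holds for other groups.

To our knowledge, no torsion-free group with Lehmer constant $1$ was known, nor any sequence of torsion-free groups whose constants tend to $1$.

\subsection*{New results}
Let $G_n=\Z^n\rtimes\langle t\rangle$, where $t$ has infinite order and permutes a basis $x_0,\dots,x_{n-1}$ of $\Z^n$ cyclically. This group is torsion-free and virtually abelian.

\begin{mainthm}\label{A}
In $\Z G_n$ we have
\[
 0<m(1-t-x_0t)\le\frac{\pi}{\sqrt{48n}},\qquad
 m(1-t-x_0t)\sim\sqrt{\frac{\pi}{24n}}\quad(n\to\infty).
\]
There is a three-generator torsion-free solvable group $S$ that contains $G_{2^k}$ for every $k$. Hence $\Lambda_1^w(S)=1$.
\end{mainthm}

\begin{mainthm}\label{B}
Let $p,q\ge2$ be coprime and let $\BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle$. For every $k\ge1$,
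\[
 \frac{1-\log2}{2(2k+1)}\le m\Bigl(1-\bigl(1+a^{(pq)^k}\bigr)^2t\Bigr)\le\frac2{\sqrt{2k+1}} .
\]
Hence the torsion-free one-relator group $\BS(p,q)$ has $\Lambda_1^w=1$.
\end{mainthm}

\begin{mainthm}\label{C}
Let $H$ be any nonabelian torsion-free group. For every $k\ge1$ there is an element $f_k\in\Z[H\wr\Z]$ with four terms such that
\[
 \frac{\log2}{4k}\le m(f_k)\le\frac2{\sqrt k}.
\]
Hence $\Lambda_1^w(H\wr\Z)=1$. In particular, $\Lambda^w_1=1$ for $(\Z\wr\Z)\wr\Z$ and for Thompson's group $F$.
\end{mainthm}

For all these groups the four Lehmer constants equal $1$, and there is no gap even for elements with at most four terms. Since $m(f^j)=j\,m(f)$, the determinants are dense in $[1,\infty)$.

\begin{mainthm}\label{D}
Let $G=S$, or let $G=H\wr\Z$ with $H$ countable, amenable, nonabelian and torsion-free. Then every $c\in(0,\infty]$ is the entropy of an ergodic action of $G$ by automorphisms of a compact connected metrizable abelian group. In particular, the question of Chung and Thom has a negative answer.
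\end{mainthm}

For $G=\Z$, all positive entropies occur if and only if Lehmer's conjecture is false \cite{Lind}. Our results do not decide that conjecture. They are also independent of the recent counterexample \cite{OAI} to the Determinant Conjecture, which has determinant below $1$ and lives on a nonsofic group with torsion. Solvable groups and the groups $\BS(p,q)$ are sofic, so they have no determinants in $(0,1)$ \cite{ES}.

\subsection*{Method}
A related computation appears in Panraksa's work on integer group determinants of $C_{p^2}\rtimes C_p$ \cite{Pan}. He treats the nonabelian factor of the determinant as a reduced norm from a cyclic crossed-product order, and uses the fact that such reduced norms take more values than norms from the commutative subring. This rests on the identity
\[
 \operatorname{nrd}(\alpha-\beta u)=N(\alpha)-N(\beta),
\]
with which he obtains a uniformizer as a difference of two norms of units (proof of Proposition~2.5 there).

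We use an analogous identity at the archimedean place, for crossed products by $\Z$ (Lemma~\ref{norm}). The strong approximation step of \cite{Pan} is not needed. The role of the units is played by elements $g$ with $m(g)=0$. If $n$ consecutive conjugates of $g$ commute and are nearly independent, a difference of two norms has logarithmic determinant $O(\sqrt n)$, and this is then divided by $n$.

The main work in Theorems~\ref{B} and~\ref{C} is to show that the result is not zero. For this we use subharmonicity, in the spirit of Herman \cite{Her}. When all conjugates of $g$ commute, determinants of the form $m(1-gt)$ are well understood; see \cite{DS,Den,LS}. The integral formula in Section~\ref{secA} is of that type.

\section{Determinants and twisted norms}

Put $m^+(X)=\tau(\log^+|X|)$. We use the following standard facts for $X,Y\in\vN(G)$.

\begin{enumerate}
\item[(F1)] $m(XY)=m(X)+m(Y)$, $m(X^*)=m(X)$, and $m(\exp X)=\operatorname{Re}\tau(X)$ \cite{FK}.
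\item[(F2)] $m(X)$ and $m^+(X)$ depend only on the moments $\tau((X^*X)^j)$. So they are unchanged by passing to a larger group, by trace-preserving automorphisms, and by multiplying $X$ on either side by a unitary.
\item[(F3)] $m^+(XY)\le m^+(X)+m^+(Y)$ \cite[Theorem~4.2]{FaK}. The function $m^+$ is norm continuous, and $m^+(X^{-1})=m^+(X)-m(X)$ for invertible $X$.
\end{enumerate}

If $\phi\colon G\to\Z$ is a homomorphism and $|\lambda|=1$, then $\gamma\mapsto\lambda^{\phi(\gamma)}\gamma$ extends to a trace-preserving automorphism of $\vN(G)$. We call it a \emph{rotation}.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item[(a)] $m(1-X)\le\log2+m^+(X)$.
\item[(b)] Let $P(z)$ be an $\vN(G)$-valued function, holomorphic near the disc $|z|\le r$. If $m(P(z))$ is constant on $|z|=r$, then $m(P(r))\ge m(P(0))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $(1-X)^*(1-X)\le2(1+X^*X)$. The logarithm is operator monotone, and $2(1+y^2)\le4\max(1,y)^2$ for $y\ge0$.

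(b) This follows from Brown's subharmonicity theorem \cite{Brown}; here is the short argument. For $\delta>0$ put $u_\delta=\tau\log(P^*P+\delta)$ and $R=(P^*P+\delta)^{-1}$. Then
\[
 \bar\partial u_\delta=\tau\bigl(R(P')^*P\bigr),\qquad
 \partial\bar\partial u_\delta=\tau\bigl(R(P')^*(1-PRP^*)P'\bigr)\ge0,
\]
because $R\ge0$ and $PRP^*\le1$. So $u_\delta(0)$ is at most the mean of $u_\delta$ on $|z|=r$. As $\delta\downarrow0$, $u_\delta$ decreases to $2m(P)$, and monotone convergence applies.
\end{proof}

\begin{lemma}[Norm identity]\label{norm}
Let $G=B\rtimes\langle t\rangle$ with $t$ of infinite order. For $g\in\Z B$ put $g_j=t^jgt^{-j}$ and $N_n(g)=g_0g_1\cdots g_{n-1}$. Then $m(1-\lambda gt)=m(1-gt)$ for $|\lambda|=1$, and for every $n\ge1$,
\[
 m(1-gt)=\frac1n\,m\bigl(1-N_n(g)t^n\bigr)\le\frac{\log2+m^+(N_n(g))}{n}.
\]
\end{lemma}

\begin{proof}
There is a rotation that fixes $B$ and sends $t$ to $\lambda t$. This gives the first claim. Next,
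\[
 \prod_{\lambda^n=1}(1-\lambda gt)=1-(gt)^n=1-N_n(g)t^n .
\]
Now apply (F1) and Lemma~\ref{basic}(a).
\end{proof}

Finally, put
\begin{equation}\label{phi}
 \varphi(\theta)=\log|1+\exp(i\theta)|=\sum_{l\ge1}\frac{(-1)^{l-1}}{l}\cos l\theta .
\end{equation}
Integrals over $\theta$ are taken with respect to normalized measure on $[0,2\pi]$. The series converges in $L^2$, with $\int\varphi=0$ and $\int\varphi^2=\pi^2/12$. By Jensen's formula, $m(1+z\gamma)=0$ whenever $|z|\le1$ and $\gamma\in G$ has infinite order.

\section{Proof of Theorem~\ref{A}}\label{secA}

The elements $x_0,\dots,x_{n-1},t^n$ form a basis of a free abelian subgroup of $G_n$. Let $\theta_0,\dots,\theta_{n-1}$ be independent uniform angles and let $\Sigma_n=\sum_j\varphi(\theta_j)$. Apply Lemma~\ref{norm} with $g=1+x_0$, and then Jensen's formula in the variable $t^n$:
\[
 m(1-t-x_0t)=\frac1n\,m\Bigl(1-t^n\prod_{j=0}^{n-1}(1+x_j)\Bigr)
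 =\frac1n\,\mathbf E\max(\Sigma_n,0)=\frac1{2n}\,\mathbf E|\Sigma_n| .
\]
The last equality holds because $\Sigma_n$ has mean zero. Its variance is $n\pi^2/12$, so
\begin{equation}\label{walk}
 0<\mathbf E|\Sigma_n|\le\pi\sqrt{n/12}.
\end{equation}
This gives the two inequalities. The variables $\Sigma_n/\sqrt n$ are bounded in $L^2$, so the central limit theorem gives $\mathbf E|\Sigma_n|\sim\sqrt{\pi n/6}$. This is the asymptotic formula.

Let $Q=\Z[\frac12]\rtimes\Z$, where the generator of the second factor acts by doubling. Let $\Omega$ be the set of left cosets in $Q$ of the subgroup $\Z\subset\Z[\frac12]$, and put
\[
 S=\Bigl(\bigoplus_{\Omega}\Z\Bigr)\rtimes Q .
\]
This group is torsion-free and solvable. It is generated by two generators of $Q$ and one basis vector. The element $t=2^{-k}\in\Z[\frac12]$ has infinite order and moves the trivial coset in a cycle of length $2^k$. Together with the basis vectors on this cycle, it generates a copy of $G_{2^k}$. \qed

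\section{Proof of Theorem~\ref{B}}

We first record an invariance property of HNN extensions; compare \cite{Ueda}. Let $\Gamma$ be an HNN extension of a group $V$, with stable letter $s$ and associated subgroups $C$ and $C'=sCs^{-1}$. Britton's lemma \cite[Ch.~IV]{LySch} says that a word
\begin{equation}\label{word}
 v_0s^{\epsilon_1}v_1\cdots s^{\epsilon_n}v_n\qquad(\epsilon_i=\pm1)
\end{equation}
with $n\ge1$ and $v_i\in V$ is nontrivial if it has no subword $sv_is^{-1}$ with $v_i\in C$ and no subword $s^{-1}v_is$ with $v_i\in C'$.

\begin{lemma}\label{twist}
Let $U\in\vN(V)$ be a unitary that commutes with $C$. Then $m(1-Uhs)=m(1-hs)$ for every $h\in\vN(V)$.
\end{lemma}

\begin{proof}
The operator $1-Uhs$ is unitarily conjugate to $1-hsU$. By (F2), it suffices to show that the trace of a word \eqref{word} with $v_i\in\vN(V)$ is unchanged when $s$ is replaced by $sU$. We use induction on $n$, the case $n=0$ being trivial.

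Let $E_C$ and $E_{C'}$ be the trace-preserving conditional expectations onto $\vN(C)$ and $\vN(C')$. Conjugation by $s$ and by $sU$ give the same isomorphism $\vN(C)\to\vN(C')$. In a subword $sv_is^{-1}$, write $v_i=E_C(v_i)+(v_i-E_C(v_i))$. The first summand produces a shorter word, with the same coefficients for $s$ and for $sU$, and the induction hypothesis applies to it. Subwords $s^{-1}v_is$ are treated in the same way with $E_{C'}$.

We may therefore assume that the word is \emph{reduced}: $E_C(v_i)=0$ in each subword $sv_is^{-1}$, and $E_{C'}(v_i)=0$ in each subword $s^{-1}v_is$. A reduced word with $n\ge1$ has trace zero. For coefficients in the complex group ring this is Britton's lemma. The general case follows by bounded strong approximation, using Kaplansky's density theorem and subtracting conditional expectations.

Now replace $s$ by $sU$ and regard the result as a word in $s$. In a subword $s^{-1}v_is$ the coefficient is unchanged. In a subword $sv_is^{-1}$ it becomes $Uv_iU^*$, and $\tau(cUv_iU^*)=\tau(cv_i)=0$ for all $c\in C$. So the new word is also reduced, and its trace is zero.
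\end{proof}

Fix $k\ge1$. Put
\[
 K=2k+1,\qquad s=t^K,\qquad x=a^{(pq)^k},\qquad f=1-(1+x)^2t .
\]
For $|j|\le k$ we have $t^jxt^{-j}=a^{d_j}$, where $d_j=p^{k-j}q^{k+j}$. Apply Lemma~\ref{norm} with $n=K$ and conjugate by $t^{-k}$. This gives
\begin{equation}\label{block}
 K\,m(f)=m(1-hs),\qquad h=\prod_{j=-k}^k(1+a^{d_j})^2 .
\end{equation}
Under the identification $a=\exp(i\theta)$ we have $\log|h|=2\Phi$, where $\Phi(\theta)=\sum_{j=-k}^k\varphi(d_j\theta)$.

\subsection*{The upper bound}
Let $r=|i-j|$. Each solution of $ld_i=l'd_j$ in positive integers has $\{l,l'\}=\{np^r,nq^r\}$ for some $n\ge1$, and there is one solution for each $n$. By \eqref{phi},
\[
 \Bigl|\int\varphi(d_i\theta)\varphi(d_j\theta)\Bigr|\le\frac{\pi^2}{12}(pq)^{-r}.
\]
Since $pq\ge6$ and $\sum_{r\in\Z}6^{-|r|}=7/5$, we get $\|\Phi\|_2^2\le7\pi^2K/60$. As $\Phi$ has mean zero, $m^+(h)=\|\Phi\|_1\le1.1\sqrt K$. By \eqref{block} and Lemma~\ref{basic}(a),
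\[
 m(f)\le\frac{\log2+1.1\sqrt K}{K}\le\frac2{\sqrt K}.
\]

\subsection*{The lower bound}
We shall compress $hs$ by a projection on which $h$ expands on average. To obtain a suitable projection we enlarge the group. Let
\[
 \widetilde G=\langle a,b,t\mid ab=ba,\ ta^pt^{-1}=a^q\rangle .
\]
This is an HNN extension of $A=\langle a,b\rangle\cong\Z^2$. It contains $\BS(p,q)$ as a retract, so by (F2) we may compute in $\vN(\widetilde G)$.

Identify $\vN(A)$ with the algebra of bounded measurable functions of $(\theta,\eta)\in[0,2\pi)\times[0,1)$, where $a=\exp(i\theta)$ and $b=\exp(2\pi i\eta)$. Let $e\in\vN(A)$ be the indicator function of the set
\[
 \{(\theta,\eta):\eta<\tfrac12(1+\cos d_0\theta)\}.
\]
It is a projection of trace $\frac12$ that commutes with $h$.

\medskip
\noindent\emph{Step 1: compression.} We claim that
\begin{equation}\label{compress}
 m(1-hs)\ge\tau(e\log|h|)+m(1-e+ese).
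\end{equation}

Put $A_j=t^jAt^{-j}$ and $a_j=t^jat^{-j}$. Let $\Gamma$ be the kernel of the map $\widetilde G\to\Z/K\Z$ that sends $t$ to $1$ and $A$ to $0$. The Reidemeister--Schreier method, with transversal $1,t,\dots,t^{K-1}$, gives
\[
 \Gamma=\bigl\langle A_0,\dots,A_{K-1},s\bigm| a_{j+1}^p=a_j^q\ (0\le j\le K-2),\ \ sa_0^ps^{-1}=a_{K-1}^q\bigr\rangle .
\]
So $\Gamma$ is an HNN extension of $V=\langle A_0,\dots,A_{K-1}\rangle$, with stable letter $s$ and $C=\langle a^p\rangle$.

For $|z|=1$, the unitary $e+z(1-e)$ lies in $\vN(A)$ and so commutes with $C$. By Lemma~\ref{twist}, $m\bigl(1-(e+z(1-e))hs\bigr)$ is constant on $|z|=1$. Lemma~\ref{basic}(b) now gives
\[
 m(1-hs)\ge m(1-ehs).
\]
Put $Y=ehs(1-e)$. Then $1-ehs=(1-Y)(1-hese)$. Since $Y^2=0$ and $\tau(Y)=0$, we have $m(1-Y)=m(\exp(-Y))=0$. Hence
\[
 m(1-ehs)=m(1-hese).
\]
Next put $P(z)=1-e+ze-hese$. For $|z|=1$,
\[
 P(z)=(1-e+ze)(1-\bar z\,hese).
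\]
The first factor is unitary, and a rotation fixing $A$ carries the second to $1-hese$. So $m(P(z))=m(1-hese)$ on the unit circle, and Lemma~\ref{basic}(b) gives $m(1-hese)\ge m(P(0))$. Finally,
\[
 P(0)=(1-e-he)(1-e+ese),\qquad m(1-e-he)=\tau(e\log|h|).
\]
This proves \eqref{compress}.

\medskip
\noindent\emph{Step 2: the first term.} For $j\ne0$ the integer $d_j$ does not divide $d_0$. So by \eqref{phi},
\begin{equation}\label{gain}
 \tau(e\log|h|)=\int(1+\cos d_0\theta)\,\Phi(\theta)=\int\cos^2d_0\theta=\frac12 .
\end{equation}

\medskip
\noindent\emph{Step 3: the second term.} Put $\sigma=2e-1$, $\sigma'=s\sigma s^{-1}$ and $w=\sigma\sigma'$. Both $\sigma$ and $\sigma'$ are self-adjoint unitaries of trace zero. We claim that $\tau(w^n)=0$ for $n\ne0$. It suffices to treat $n\ge1$.

Since $\int_0^1\sigma\,d\eta=\cos d_0\theta$, the Fourier support of $\sigma$ lies in
\[
 \Xi=\{x,x^{-1}\}\cup(A\smallsetminus\langle a\rangle).
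\]
The Fej\'er means of $\sigma$ are supported in $\Xi$ and converge to $\sigma$ boundedly and strongly. So it is enough to show that a product of $n$ elements of the form $\gamma s\gamma's^{-1}$, with $\gamma,\gamma'\in\Xi$, is nontrivial in $\widetilde G$. We have
\[
 t^{-k}(\gamma s\gamma's^{-1})t^k=(t^{-k}\gamma t^k)\,t\,(t^k\gamma't^{-k})\,t^{-1}.
\]
If $\gamma=x^{\pm1}$, replace the first bracket by $a^{\pm p^{2k}}$. If $\gamma'=x^{\pm1}$, replace the second by $a^{\pm q^{2k}}$. Now multiply $n$ such words.

An element of $A$ standing between $t^{-1}$ and $t$ either lies outside $\langle a\rangle$ or equals $a^{\pm p^{2k}}$, so it is not in $\langle a^q\rangle$. An element standing between $t$ and $t^{-1}$ either lies outside $\langle a\rangle$ or equals $a^{\pm q^{2k}}$, so it is not in $\langle a^p\rangle$. By Britton's lemma for $\widetilde G$, the product is nontrivial. This proves the claim.

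Each $\sigma w^n$ is unitarily conjugate to $\sigma$ or to $\sigma'$, so it has trace zero. Hence $\tau(ew^n)=0$ for $n\ne0$. Thus the measure $\psi\mapsto\tau(e\,\psi(w))$ on the unit circle is one half of the Haar probability measure.

Put $e'=ses^{-1}$ and $Z=e+e'-1=\frac12(\sigma+\sigma')$. Direct multiplication gives
\[
 eZ^2=Z^2e=ee'e,\qquad Z^2=\tfrac14|1+w|^2 .
\]
Since $(1-e+ese)(1-e+ese)^*=1-e+ee'e$, we obtain
\begin{equation}\label{loss}
 m(1-e+ese)=\tau(e\log|Z|)=\frac12\int(\varphi-\log2)=-\frac12\log2 .
\end{equation}

Combining \eqref{block}, \eqref{compress}, \eqref{gain} and \eqref{loss} gives $K\,m(f)\ge\frac12(1-\log2)$. \qed

\section{Proof of Theorem~\ref{C}}\label{secC}

We use the following results. An element $T$ of a $\mathrm{II}_1$ factor has a \emph{Brown measure} $\mu_T$. This is a compactly supported probability measure on $\mathbf C$ such that
\[
 m(\lambda-T)=\int\log|\lambda-\zeta|\,d\mu_T(\zeta)
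\]
for all $\lambda\in\mathbf C$ \cite{Brown}. Haagerup and Schultz \cite[Theorems~1.1 and~8.1]{HS} proved that $|T^n|^{1/n}$ converges strongly to a positive operator, whose distribution is the image of $\mu_T$ under $\zeta\mapsto|\zeta|$. The operators $|T^n|^{1/n}$ have norm at most $\|T\|$, and $\log^+$ is continuous. With Jensen's formula this gives
\begin{equation}\label{HS}
 \lim_{n\to\infty}\frac{m^+(T^n)}n=\int\log^+|\zeta|\,d\mu_T(\zeta)=\int m\bigl(\exp(i\theta)-T\bigr).
\end{equation}

\subsection*{The elements}
Write $H\wr\Z=(\bigoplus_{j\in\Z}H)\rtimes\langle t\rangle$. For $y\in\Z H$, let $y_j=t^jy_0t^{-j}$ be its copy in coordinate $j$. Choose $u,v\in H$ with $uv\ne vu$. We may assume that $H$ is countable.

The element $t^2$, the copy of $H$ in coordinate $0$, and $u_1$ generate a subgroup isomorphic to $(H\times\Z)\wr\Z$. It has infinite index, since $\langle u\rangle\ne H$. We work in this subgroup and replace $H,u,v$ by $H\times\Z$, $(u,1)$, $(v,0)$. So from now on there is a homomorphism $\phi\colon H\wr\Z\to\Z$ with
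\[
 \phi(u_j)=1,\qquad\phi(v_j)=\phi(t)=0 .
\]
All nontrivial conjugacy classes of $H\wr\Z$ are infinite, so $\vN(H\wr\Z)$ is a $\mathrm{II}_1$ factor.

Fix $k\ge1$ and put
\[
 x_j=u_jv_{j+k},\qquad T=(1+x_0)^2t,\qquad f_k=1-T .
\]

\subsection*{The upper bound}
The elements $x_0,\dots,x_{k-1}$ have disjoint supports, so they form a basis of a free abelian group. Hence $m^+\bigl(N_k((1+x_0)^2)\bigr)=\mathbf E|\Sigma_k|$. By Lemma~\ref{norm} and \eqref{walk},
\[
 m(f_k)\le\frac{\log2+\pi\sqrt{k/12}}k\le\frac2{\sqrt k}.
\]

\subsection*{The lower bound}
By Lemma~\ref{norm}, the last integrand in \eqref{HS} is constant. So
\begin{equation}\label{lyap}
 m(f_k)=\lim_{n\to\infty}\frac{m^+(T^n)}{n}.
\end{equation}
We show that $m^+(T^n)$ grows linearly, by following the conjugates of $v_0$ under the twisted norms. Put
\[
 g_j(z)=(1+zx_j)^2,\qquad P_n(z)=g_0(z)g_1(z)\cdots g_{nk-1}(z),
\]
so that $T^{nk}=P_n(1)t^{nk}$. For $|z|<1$ the operator $P_n(z)$ is invertible and $m(P_n(z))=0$. On this disc define holomorphic functions
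\[
 \beta_n(z)=P_n(z)^{-1}v_0P_n(z),\qquad D_n(z)=\beta_n(z)-\beta_{n-1}(z)\qquad(n\ge0),
\]
where $\beta_{-1}=0$. Thus $D_0=\beta_0=v_0$.

If $k\nmid j$, then $g_j$ involves no coordinate divisible by $k$. By induction, $\beta_n$ involves only the coordinates $0,k,\dots,nk$, and $\beta_{n+1}=g_{nk}^{-1}\beta_ng_{nk}$. In particular $\beta_{n-1}$ commutes with $g_{nk}$, which involves only the coordinates $nk$ and $(n+1)k$. Therefore
\[
 D_{n+1}=g_{nk}^{-1}(\beta_ng_{nk}-g_{nk}\beta_n)=g_{nk}^{-1}(D_ng_{nk}-g_{nk}D_n).
\]
Put $c=vu-uv\in\Z H$. Since $g_{nk}=1+2z\,u_{nk}v_{(n+1)k}+O(z^2)$, induction gives
\begin{equation}\label{leading}
 D_n(z)=(2z)^n\,c_0c_k\cdots c_{(n-1)k}\,v_{nk}+O(z^{n+1}).
\end{equation}
The element $(vu)^{-1}uv$ is nontrivial and so has infinite order. Hence $m(c)=0$.

By \eqref{leading}, $z^{-n}D_n(z)$ is holomorphic on the unit disc, and $m$ takes the value $n\log2$ on it at $z=0$. The rotation defined by $\phi$ and $\lambda$ sends $D_n(z)$ to $D_n(\lambda z)$, so $m(D_n(z))$ depends only on $|z|$. Lemma~\ref{basic}(b) yields
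\begin{equation}\label{big}
 m(D_n(r))\ge n\log(2r)\qquad(0<r<1).
\end{equation}

On the other hand, $D_n=\beta_n(1-\beta_n^{-1}\beta_{n-1})$ and $m(\beta_n)=0$. Since $m(P_n)=0$, (F3) gives $m^+(\beta_n^{\pm1})\le2m^+(P_n)$. By Lemma~\ref{basic}(a) and (F3), for $n\ge1$,
\[
 m(D_n(r))\le\log2+2m^+(P_n(r))+2m^+(P_{n-1}(r)).
\]
Compare this with \eqref{big} and let $r\to1$, using the norm continuity of $m^+$. We obtain
\[
 (n-1)\log2\le2m^+(T^{nk})+2m^+(T^{(n-1)k}).
\]
Divide by $n$ and let $n\to\infty$. By \eqref{lyap}, $\log2\le4k\,m(f_k)$.

\subsection*{Thompson's group}
The group $F$ is torsion-free and nonabelian, and it is well known to contain $F\wr\Z$. Indeed, the elements supported in $[\frac14,\frac12]$ form a copy of $F$. If $t\in F$ sends $\frac14$ to $\frac12$, then the conjugates of this copy by the powers of $t$ are supported in intervals with disjoint interiors. Hence $\Lambda^w_1(F)=1$. \qed

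\section{Proof of Theorem~\ref{D}}

We use three known results about a countable amenable group $G$.
\begin{enumerate}
\item If $f\in\Z G$ is not a zero divisor, then $\rho(\Z G/\Z Gf)=m(f)$ (Li and Thom \cite{LT}).
\item The entropy $\rho$ is additive on countable direct sums \cite[Corollary~3.3]{CT}.
\item The action on the dual of $M$ is ergodic if every nonzero element of $M$ has an infinite orbit \cite[Lemma~1.2]{Sch}.
\end{enumerate}

Sections~\ref{secA} and~\ref{secC} provide elements $f\in\Z G$ with $m(f)$ positive and arbitrarily small. Each has the form $f=1-gt$ with $g\in\Z B$, for a subgroup $G'=B\rtimes\langle t\rangle$ of infinite index in $G$. It is not a zero divisor, because $f$ and $f^*$ are injective on $\ell^2(G)$. So $M_f=\Z G/\Z Gf$ has entropy $m(f)$. This already answers the question of Chung and Thom.

Put $M'=\Z G'/\Z G'f$. Then
\[
 M_f=\bigoplus_{\gamma G'\in G/G'}\gamma M' .
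\]
A nonzero element of $M_f$ has finite nonempty support in the infinite transitive $G$-set $G/G'$. Its orbit is therefore infinite.

Next we show that $M'$, and hence $M_f$, is torsion-free as an abelian group. Suppose that $\ell y=y'f$, with $\ell$ prime and $y,y'\in\Z G'$. Grade $(\Z/\ell\Z)G'$ by the exponent of $t$. Right multiplication by $1-gt$ preserves the lowest homogeneous part of a nonzero element, so it is injective. Hence $y'\in\ell\,\Z G'$ and $y\in\Z G'f$, as required.

Now let $c\in(0,\infty]$. Since the values $m(f)$ are positive and arbitrarily small, there is a sequence $f^{(1)},f^{(2)},\dots$ of these elements, with repetitions allowed, such that $\sum_im(f^{(i)})=c$. The module $M=\bigoplus_iM_{f^{(i)}}$ is countable and torsion-free as an abelian group, so its dual is compact, metrizable and connected. All nonzero elements of $M$ have infinite orbits, so the action is ergodic. Its entropy is $c$. \qed

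\end{document}
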